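\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,tikz-cd,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\WA}{\mathscr{W}_{\hat S}^{\mathcal A}}
\newcommand{\WX}{\mathscr{W}_{\hat S}^{\mathcal X}}
\newcommand{\Apos}{\mathcal{A}^+_{\operatorname{PGL}_3,\hat S}(\mathbb{Z}^t)}
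\newcommand{\uf}{\mathrm{uf}}

\title{Intersections of $\SL_3$-webs in arbitrary cluster charts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Shen, Sun and Weng proved that the intersection numbers of a reduced $(\SL_3,\A)$-web with the edges and tripods of an ideal triangulation are its tropical Fock--Goncharov coordinates. On a surface without punctures, we extend their theorem from triangulations to all seeds. In particular, we show that every cluster monomial is, up to sign, a reduced web. This was conjectured by Fomin and Pylyavskyy for $\operatorname{Gr}(3,n)$ and, in quantum form, by Ishibashi and Yuasa for surfaces. We deduce that the intersection pairing equals the Fock--Goncharov pairing whenever one of its arguments lies in the cluster complex.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kuperberg's non-elliptic webs \cite{K96} form a basis of the tensor invariants of $\SL_3$. On a decorated surface $\hat S$ they come in two kinds. The $\A$-webs end on the boundary intervals, and the $\X$-webs end at the marked points. Shen, Sun and Weng \cite{SSW} defined an intersection pairing
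\[
\I:~\WA\times\WX\longrightarrow \tfrac13\Z
\]
between the reduced webs of the two kinds. They showed that pairing with the edges and tripods of an ideal triangulation gives tropical coordinates on $\WA$, and that flips act by octahedron relations.

Triangulations account for only a small part of the cluster charts of the moduli space $\A_{\SL_3,\hat S}$. The present paper shows that webs and their intersections describe all of them.

\subsection{Background}

The space $\A_{\SL_3,\hat S}$ of decorated local systems has a cluster structure, with one seed $\s_\T$ for each ideal triangulation $\T$ \cite{FG06}. Every $\X$-web $V$ defines a function $F_V$ on it, and the variables of $\s_\T$ are the functions of the oriented edges and inward tripods of $\T$.

Apart from a few small surfaces, the mutation class contains infinitely many quivers, and a general seed has no known topological description. Fomin and Pylyavskyy \cite[\S9]{FP16} conjectured that, on a disk, every cluster monomial is nevertheless the function of a single non-elliptic web. Ishibashi and Yuasa \cite[Conjecture 4]{IY23} extended the conjecture to quantum cluster monomials on surfaces without punctures.

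The duality conjectures of \cite{FG09} attach a function $\vartheta_m$ to each integral tropical point $m$ of the dual cluster variety. We take $\vartheta_m$ to be the theta function of \cite{GHKK18}. The \emph{Fock--Goncharov pairing} is $\I_{FG}(l,m)=\vartheta_m^t(l)$, where $l$ is a tropical point of $\A_{\SL_3,\hat S}$. In \cite[\S4.3]{SSW} it is expected that $\I$ realizes $\I_{FG}$, and conjectured that $\I_{FG}(l,m)$ is the maximum over all seeds $\s$ of the dot product $\langle l,m\rangle_\s$ of the coordinates.

\subsection{Main results}

By \cite{DS20a,DS20b,SSW} there is a canonical bijection $[W]\mapsto l_W$ from $\WA$ to the cone $\Apos$ of \cite{GS15}. For a seed $\s$, let $\mathbf{Hive}(\s)$ be the image of this cone in the chart of $\s$, and let $\varphi_{\s',\s}$ denote the tropical cluster transformations. For $\s=\s_\T$ these are the usual hives and octahedron relations.

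\begin{theorem}\label{thm:main}
Let $\hat S$ be a decorated surface without punctures. Every cluster monomial $z$ on $\A_{\SL_3,\hat S}$ equals $\pm F_V$ for a unique $[V]\in\WX$, and
\[
\I([W],[V])=z^t(l_W)\qquad\text{for all }[W]\in\WA .
\]
Hence, for every seed $\s$, intersecting with the webs of its variables gives a bijection $i_\s$ from $\WA$ to $\mathbf{Hive}(\s)$, and the following diagram commutes for any two seeds:
\[
\begin{tikzcd}[row sep=small]
 & \mathbf{Hive}(\s)\arrow{dd}{\varphi_{\s',\s}}\\
\WA\arrow{ru}{i_\s}\arrow{rd}[swap]{i_{\s'}} & \\
 & \mathbf{Hive}(\s')
\end{tikzcd}
\]
\end{theorem}

As consequences, we obtain the Fomin--Pylyavskyy conjecture on cluster monomials for every $\operatorname{Gr}(3,n)$ (Corollary \ref{cor:Gr}) and the Ishibashi--Yuasa conjecture (Theorem \ref{thm:quantum}), both up to sign. With punctures, Theorem \ref{thm:main} cannot hold for all seeds. Proposition \ref{prop:punct} proves it for the charts obtained by cutting the punctures open, which include those of triangulations.

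Our second result concerns arbitrary pairs of webs. We say that $m$ lies in the \emph{cluster complex} if its mutable coordinates are non-negative in some seed. We say the same of $l$ if all the exchange ratios $\hat y_k$ of some seed satisfy $\hat y_k^t(l)\le0$.

\begin{theorem}\label{thm:pairing}
Let $\hat S$ have no punctures and at least two marked points. For every $[V]\in\WX$, the function $F_V$ has a leading monomial in every seed, and the exponents of these monomials are the coordinates of a single tropical point $m_V$. For all $[W]\in\WA$,
\begin{equation}\label{eq:sandwich}
\max_\s\,\langle l_W,m_V\rangle_\s\ \le\ F_V^t(l_W)\ \le\ \I([W],[V]).
\end{equation}
If $l_W$ or $m_V$ lies in the cluster complex, then all three numbers equal $\I_{FG}(l_W,m_V)$.
\end{theorem}

In finite cluster type this proves $\I=\I_{FG}$ for all pairs. In general we do not prove the equality when both points lie outside the cluster complex, and that case remains open. The conjectured maximum formula cannot be used to reach it: Example \ref{ex:counter} shows that the formula fails for $\I_{FG}$ on a cluster ensemble of rank two, and for $\I$ on a torus with one boundary component.

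The proof has two parts. We first show that skein relations never increase intersection numbers. Since the two kinds of webs can exchange roles, this bounds the pairing of a product in either argument. An induction on seeds then shows that these bounds are sharp on cluster monomials.

\subsection{Historical comments}

The tropical coordinates of reduced webs are due to Douglas and Sun \cite{DS20a,DS20b}. Kim \cite{Kim20} identified them with the highest degrees of trace functions in the charts of triangulations. Ishibashi and Kano \cite{IK22} related the two kinds of webs by shifting endpoints, as we do in Section \ref{sec:shift}. Coordinates have since been constructed for $\mathfrak{sp}_4$ \cite{ISY25} and for closed surfaces \cite{SW26}. Le \cite{Le21} studied the tropical pairing through minimal networks in affine buildings.

Fomin and Pylyavskyy \cite{FP16} proved that planar trees are cluster or frozen variables. Fraser \cite{Fr20} proved their conjecture on cluster monomials for $\operatorname{Gr}(3,9)$, which is of finite mutation type. The equality of the skein and cluster algebras, which we use, is due to Ishibashi, Oya and Shen \cite{IOS23}, building on \cite{IY23}.

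Our induction borrows two ideas from the theory of cluster bases. Controlling a function by its two extreme monomials, and passing from seed to seed with the help of the twist automorphism, follows Qin \cite{Qin19,Qin20}. The intersection number plays the part taken by degrees of $R$-matrices in \cite{KKKO18} and by the tropical invariant in \cite{Cao23}. Lemma \ref{lem:tighten} is Kuperberg's technique of minimal cut paths \cite{K96}.

\section{Definitions}

This section fixes notation and states the results that we quote. A decorated surface is connected, oriented, and admits an ideal triangulation. Unless stated otherwise, $\hat S$ has no punctures and at least two marked points.

\subsection{Webs and intersections}

A \emph{web} is an embedded oriented graph whose interior vertices are trivalent sinks or sources. Closed loops are allowed. The ends of an $\A$-web lie on the boundary intervals, and those of an $\X$-web lie at the marked points. A bar denotes reversal of orientation.

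\begin{defn}
A web is \emph{non-elliptic} if it has no contractible loop and no internal bigon or square. A \emph{U-, Y- or H-face} is a disk face, between two consecutive ends on one boundary interval or at one marked point, that is bounded by a path with $0$, $1$ or $2$ trivalent vertices. A non-elliptic web is \emph{reduced} if it has no such face. The sets $\WA$ and $\WX$ consist of the reduced webs up to isotopy and exchange of parallel loops or arcs.
\end{defn}

A transverse crossing of $W$ and $V$ counts $\frac13$ if $W$ passes to the right of $V$, and $\frac23$ otherwise. The total is $i(W,V)$, and $\I(W,V)$ is its minimum over the representatives of the two classes. Note that
\begin{equation}\label{eq:sym}
i(W,V)=i(\bar W,\bar V)=i(\bar V,W).
\end{equation}
Modulo $\Z$, the number $i(W,V)$ depends only on the classes of $W$ and $V$ in relative homology with $\Z/3$ coefficients.

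A reduced $\A$-web on a triangle consists of a honeycomb and corner arcs \cite[\S2.2]{SSW}. The honeycomb meets each side $|\eta|$ times. Its ends all point inward or all point outward, according to the sign of $\eta\in\Z$. We call a corner arc at the vertex $a$ \emph{heavy} if it contributes $\frac23$ to the sides directed towards $a$, and \emph{light} otherwise. Heavy arcs turn around their vertex in one fixed sense, and light arcs in the other.

\begin{theorem}[{\cite[Proposition 2.5, Theorem 3.1, \S3.4]{SSW}}]\label{thm:SSW}
Let $\T$ be an ideal triangulation of any decorated surface, and let $W$ be a reduced $\A$-web.
\begin{enumerate}
\item After doubling the interior edges, $W$ can be isotoped to be reduced in each triangle and a ladder in each bigon. The two sides of a ladder meet the same number of strands of each orientation.
\item In this position, $\I(W,e)=i(W,e)$ for every oriented edge $e$. For the inward tripod $Y$ of a triangle with $N_h$ heavy and $N_l$ light arcs, $\I(W,Y)=|\eta|+\frac13N_h+\frac23N_l$. These values are attained inside the triangle, and no homotopy of $e$ or $Y$ lowers them.
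\item These numbers are the coordinates of a point $l_W\in\Apos$ that does not depend on $\T$. The map $[W]\mapsto l_W$ is a bijection.
\end{enumerate}
\end{theorem}

\subsection{Web functions}

A point of $\A_{\SL_3,\hat S}$ is an $\SL_3$-local system together with a vector $f_a$ and a covector $\xi_a$ at each marked point $a$, such that $\xi_a(f_a)=0$. A \emph{diagram} $E$ is an $\X$-web that may have crossings. Place $f_a$ on the ends leaving $a$, place $\xi_a$ on the ends entering $a$, and place volume forms at the trivalent vertices. Contraction along the edges gives a function $F_E$, and superposition of diagrams corresponds to multiplication. These functions span the ring $\mathscr S$ of regular functions, and they satisfy the skein relations \cite{FP16,IY23}:
\begin{itemize}
\item a crossing is the sum of its oriented smoothing and its H-shaped resolution;
\item a contractible loop equals $3$, an internal bigon equals $-2$ times a strand, and an internal square is the sum of its two smoothings;
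\item a diagram with a U- or Y-face vanishes, and the rung of an H-face may be erased.
\end{itemize}

The oriented boundary arcs give the frozen variables. Let $\B$ be the set of reduced $\X$-webs in which boundary arcs may have arbitrary integer multiplicities. Let $\mathscr U$ be the upper cluster algebra, with the frozen variables inverted.

\begin{theorem}[{\cite{FS22}, \cite[Theorem 2]{IY23}, \cite[Theorems 1 and 2]{IOS23}}]\label{thm:basis}
The functions $F_V$ with $V\in\WX$ form a basis of $\mathscr S$, and those with $V\in\B$ form a basis of $\mathscr U$. Their Laurent expansions have integer coefficients.
\end{theorem}

For $f\in\mathscr U$, let $\supp f\subset\B$ be the set of webs that occur in its expansion. The \emph{weight} of a web is the list of its numbers of incoming and outgoing ends at the marked points. It defines a grading of $\mathscr U$.

\subsection{Seeds and tropical points}

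A seed $\s$ consists of variables $(x_i)_{i\in I}$ and an exchange matrix $B=(b_{ik})$. Its columns $b_k\in\Z^I$ are indexed by the mutable set $I_\uf$. Put $\hat y_k=x^{b_k}$ and $[r]_+=\max\{r,0\}$. Mutation at $k$ replaces $x_k$ by
\[
x_k'=x^{u_k}(1+\hat y_k),\qquad u_k=-e_k+[-b_k]_+ .
\]
A \emph{cluster monomial} is $x^a$ with $a\in\N^I$. We call $x^a$ a \emph{localized} cluster monomial if only its mutable exponents are required to be non-negative.

Let $l$ be a tropical point with coordinates $a\in\mathbb R^I$ in $\s$. For a Laurent polynomial $f$, let $f^t(l)$ be the maximum of $a\cdot b$ over the exponents $b$ of $f$. This extends to a valuation on rational functions. It does not depend on $\s$, because the initial forms of the variables of an adjacent seed are again algebraically independent. Under mutation at $k$, the numbers $y_j=\hat y_j^t(l)$ change by the rule
\begin{equation}\label{eq:tropX}
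y_k'=-y_k,\qquad y_j'=y_j+[b_{jk}]_+[y_k]_+-[-b_{jk}]_+[-y_k]_+\quad(j\ne k).
\end{equation}
The same rule, applied to all $j\in I$, defines the tropical points of the dual cluster variety.

The exchange ratios of $\s_\T$ are as follows \cite[\S4.1]{SSW}. For a tripod $Y$, let $C$ be the union of the three sides of its triangle, oriented cyclically. Then $\hat y_Y^{\pm1}=F_C/F_{\bar C}$, and the exchange relation is
\begin{equation}\label{eq:face}
F_YF_{\bar Y}=F_C+F_{\bar C}.
\end{equation}
For an interior edge $e$ directed towards $a$, let $Y_1,Y_2$ be the tripods of the two adjacent triangles. Let $c_1,c_2$ be the other sides at the two corners next to the terminal end of $e$, also directed towards $a$. Then $\hat y_e^{\pm1}=F_{c_1}F_{Y_2}/F_{c_2}F_{Y_1}$.

\begin{lemma}\label{lem:shear}
Let $W$ be in the position of Theorem \ref{thm:SSW}.
\begin{enumerate}
\item We have $\I(W,Y)+\I(W,\bar Y)=\max\{F_C^t(l_W),F_{\bar C}^t(l_W)\}$.
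\item Up to signs that do not depend on $W$, the number $\hat y_Y^t(l_W)$ equals $\eta$, and $\hat y_e^t(l_W)$ is the difference of the numbers of heavy arcs at the two corners next to the terminal end of $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $N=N_h+N_l$. The numbers $F_C^t(l_W)$ and $F^t_{\bar C}(l_W)$ are $N+\max\{2\eta,-\eta\}$ and $N+\max\{\eta,-2\eta\}$, in some order. Since $\I(W,\bar Y)=\I(\bar W,Y)$, the left side of (1) is $N+2|\eta|$. This gives (1) and the claim on $\hat y_Y$. By Theorem \ref{thm:SSW}(2), the number of heavy arcs between $e$ and $c_j$ is $\I(W,e)+\I(W,c_j)-\I(W,Y_j)$, which gives the claim on $\hat y_e$.
\end{proof}

\section{Reduced Webs and Seeds}

In this section we prove Theorem \ref{thm:main}.

\subsection{Skein relations and intersections}

Fix a non-elliptic web $W$. For an oriented path $c$ transverse to $W$, put
\[
|c|=i(W,c),\qquad \delta(c)=|\bar c|-|c| .
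\]
Then $|c|+|\bar c|$ is the number of crossings, and $|\bar c|\le2|c|$.

\begin{lemma}\label{lem:tighten}
Let $Q$ be an embedded polygon whose corners avoid $W$ and whose sides are transverse to $W$. The sides can be pushed into $Q$, with the corners fixed, so that $W\cap Q$ becomes a reduced $\A$-web on $Q$. Neither $|c|$ nor $|\bar c|$ increases for any side $c$.
\end{lemma}

\begin{proof}
The web $W\cap Q$ is non-elliptic. If it has a U-, Y- or H-face along a side, push the side across that face. A U-face removes two crossings. A Y-face replaces two crossings of one sign by a crossing of the other sign, so a contribution $\frac23$ stays $\frac23$ and a contribution $\frac43$ becomes $\frac13$. An H-face exchanges two crossings. Each step removes an arc or a vertex from $Q$, so the process stops.
\end{proof}

\begin{lemma}\label{lem:ineq}
Suppose that $W\cap Q$ is reduced. Write $xy$ for the side directed from $x$ to $y$.
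\begin{enumerate}
\item If $Q$ is a bigon, then $W\cap Q$ consists of parallel arcs joining its two sides.
\item If $Q$ is a triangle with corners $x,y,z$, then $\delta(xy)-\delta(xz)\le|zy|$.
\item If $Q$ has consecutive corners $w_1,b_1,w_2,b_2$, then $\delta(w_1b_1)+\delta(w_2b_2)\le|w_2b_1|+|w_1b_2|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), regard the bigon as a triangle with one side disjoint from $W$.

For (2), both sides are additive over the components of $W\cap Q$. A corner arc at $x$ contributes $0$ to the left side. A corner arc at $y$ or $z$ contributes at most $\frac13$ to the left side and at least $\frac13$ to the right side. The honeycomb gives the same value to $|zy|$, $|yx|$ and $|xz|$. This value is $|\eta|/3$ or $2|\eta|/3$, and the left side is then $-2|\eta|/3$ or $2|\eta|/3$ respectively.

For (3), apply Theorem \ref{thm:SSW}(1) to the diagonal $w_1w_2$. Its two copies have the same value of $\delta$. By (2),
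\[
\delta(w_1b_1)-\delta(w_1w_2)\le|w_2b_1|,\qquad \delta(w_2b_2)-\delta(w_2w_1)\le|w_1b_2| .
\]
Add these and use $\delta(w_1w_2)+\delta(w_2w_1)=0$.
\end{proof}

\begin{proposition}\label{prop:mono}
Let $W$ be a non-elliptic $\A$-web, and let $E$ be a diagram transverse to $W$. Every class in $\supp F_E$ has a representative $V$ with $i(W,V)\le i(W,E)$. Moreover, $i(W,V)\equiv i(W,E)$ modulo $\Z$.
\end{proposition}

\begin{proof}
We reduce $E$ by skein relations, and show that each resulting term can be drawn without increasing $i(W,\cdot)$.

Crossings can be resolved away from $W$, so we may assume that $E$ is embedded. Removing a contractible loop does not increase $i(W,\cdot)$, and terms with a U- or Y-face vanish. In the remaining cases we first apply Lemma \ref{lem:tighten} to the face $Q$ being removed. This is an isotopy of $E$.

\emph{Bigon.} Two edges $c_1,c_2$ are replaced by $\bar c_1$. If $|c_1|\le|c_2|$, then $|\bar c_1|\le|c_1|+|c_2|$.

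\emph{Square.} Let $w_1,w_2$ be the sources and $b_1,b_2$ the sinks. One smoothing replaces the four edges by the paths $b_1w_1$ and $b_2w_2$. Lemma \ref{lem:ineq}(3) says that
\[
|b_1w_1|+|b_2w_2|\le|w_1b_1|+|w_2b_2|+|w_2b_1|+|w_1b_2| .
\]
The other smoothing is symmetric.

\emph{H-face.} Let $o$ be the marked point, $b$ the sink and $w$ the source. The edges $ob$, $wo$, $wb$ are replaced by $bo$ and $ow$. Lemma \ref{lem:ineq}(2), with $(x,y,z)=(o,b,w)$, says that
\[
|bo|+|ow|\le|ob|+|wo|+|wb| .
\]

Each of these steps gives an embedded web and lowers the number of vertices, so the process ends with reduced webs. By Theorem \ref{thm:basis}, every class in $\supp F_E$ is among them. All steps preserve the homology class modulo $3$, which gives the congruence.
\end{proof}

To apply this to a product, we need one representative of $[W]$ that is optimal for both factors.

\begin{lemma}\label{lem:swap}
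For every representative $W$ of a class in $\WA$, the number $\I(W,V)$ is the minimum of $i(W,V')$ over the representatives $V'$ of $[V]$.
\end{lemma}

\begin{proof}
Fix a reduced $V$. It suffices to show that two adjacent parallel components of $W$ can be exchanged without increasing $i(W,V)$. We may assume that they are $c_1$ and $\bar c_2$, with $c_1$ and $c_2$ oriented alike. Let $R$ be the region between them. In this proof put $|c|=i(c,V)$. By \eqref{eq:sym}, Lemmas \ref{lem:tighten} and \ref{lem:ineq} apply to this length.

We claim that $R$ contains a simple curve $c$, parallel to $c_1$, with $|c|+|\bar c|\le|c_1|+|\bar c_2|$. Two copies of $c$ can then replace $c_1$ and $\bar c_2$ in either order.

If the components are arcs, regard $R$ as a bigon and apply Lemmas \ref{lem:tighten} and \ref{lem:ineq}(1).

If they are loops, choose an arc across the annulus $R$. Two of its lifts, $n$ turns apart, cut a disk out of the universal cover of $R$. Regard this disk as a bigon, with the $n$-fold lift of $c_1$ as one side. The same lemmas give a path $p$ with $|p|\le n|c_1|$ and $|\bar p|\le n|\bar c_2|+K$, where $K$ does not depend on $n$. The path projects to a closed curve of winding number $n$. Smoothing its self-crossings gives at least $n$ essential simple loops. One of them meets $V$ at most $|c_1|+|\bar c_2|+K/n$ times. For large $n$ this proves the claim.
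\end{proof}

\begin{corollary}\label{cor:sub}
Let $W,V_1,V_2$ be reduced. If $V\in\supp(F_{V_1}F_{V_2})$, then
\[
\I(W,V_1)+\I(W,V_2)-\I(W,V)\in\N .
\]
This number is zero if $V$ is the union of $V_1$ and $V_2$, disjoint away from the marked points.
\end{corollary}

\begin{proof}
Fix $W$, superimpose optimal representatives of $V_1$ and $V_2$, and apply Proposition \ref{prop:mono}. In the second case, any representative of $V$ restricts to representatives of $V_1$ and $V_2$, which gives the opposite inequality.
\end{proof}

\subsection{Shifts}\label{sec:shift}

Let $U$ be a reduced $\X$-web. Slide all its ends along the boundary into the adjacent intervals, in the same direction at every marked point. We choose the direction for which a strand entering $a$ comes to turn around $a$ in the heavy sense. A strand leaving $a$ then turns in the light sense. Call the resulting $\A$-web $W_+(U)$. Let $W_-(U)$ be obtained by sliding $\bar U$ in the other direction.

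Both maps are bijections from $\WX$ to $\WA$. Define $\rho$ by $W_+(\rho U)=W_-(U)$. Thus $\rho$ reverses orientations and rotates each boundary component by one marked point. It induces an algebra automorphism of $\mathscr U$ with $\rho(F_U)=F_{\rho U}$. By \eqref{eq:sym}, we may put
\[
\J(U,V):=\I(W_+(U),V)=\I(W_-(V),U).
\]
Indeed, both numbers count the crossings of $U$ and $V$, placed so that the ends of $U$ follow the ends of $V$ at each marked point. Put $l_U^\pm=l_{W_\pm(U)}$. The coordinates of $l^+_U$ and $l^-_U$ in $\s_\T$ are $\J(U,x_i)$ and $\J(x_i,U)$, where we identify a variable with its web.

Let $c$ be a boundary arc. By Theorem \ref{thm:SSW}(2), the numbers $\J(U,c)$ and $\J(c,U)$ are linear functions of the weight of $U$. By Corollary \ref{cor:sub}, the pairing $\J$ is additive when $c$ is added to either argument. So $\J$ and $l^\pm$ extend to $\B$. Adding $c$ to $U$ changes both $\J(U,V)$ and $F_V^t(l^+_U)$ by $\J(c,V)$. Hence a comparison between these two numbers extends from $\WX$ to $\B$.

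\begin{proposition}\label{prop:J}
Let $U,V,V_1,V_2\in\B$.
\begin{enumerate}
\item We have $\J(U,V)=\J(\rho V,U)=\J(\rho U,\rho V)$ and $l^-_U=l^+_{\rho U}$.
\item If $V\in\supp(F_{V_1}F_{V_2})$, then
\[
\J(U,V_1)+\J(U,V_2)-\J(U,V)\in\N,\qquad \J(V_1,U)+\J(V_2,U)-\J(V,U)\in\N .
\]
Both numbers vanish if $U$ is a boundary arc.
\item The maps $U\mapsto l^+_U$ and $U\mapsto l^-_U$ are injective.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from the definitions. Part (2) is Corollary \ref{cor:sub} for $W_+(U)$ and $W_-(U)$, together with the additivity of weights. Part (3) follows from Theorem \ref{thm:SSW}(3) after adding enough boundary arcs.
\end{proof}

\begin{defn}
A web $V\in\B$ is \emph{exact} if $\J(U,V)=F_V^t(l_U^+)$ for all $U\in\B$.
\end{defn}

By Proposition \ref{prop:J}(1), an exact web also satisfies $\J(V,U)=F_V^t(l_U^-)$. The edges and inward tripods of any triangulation are exact by Theorem \ref{thm:SSW}. Outward tripods are exact by \eqref{eq:face} and Lemma \ref{lem:shear}(1).

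\begin{lemma}\label{lem:rho}
A web $V$ is exact if and only if $\rho V$ is exact.
\end{lemma}

\begin{proof}
Let $x_i$ be the variables of $\s_\T$. The $\rho x_i$ are the oriented edges and outward tripods of the rotated triangulation $\T'$. They are exact, and they form the cluster obtained from $\s_{\T'}$ by mutating at all tripods. So
\[
(\rho x_i)^t(l^+_{\rho U})=\J(\rho U,\rho x_i)=\J(U,x_i)=x_i^t(l_U^+).
\]
Tropicalization can be computed in any seed, so $(\rho f)^t(l^+_{\rho U})=f^t(l^+_U)$ for all $f$. The lemma follows from $\J(\rho U,\rho V)=\J(U,V)$.
\end{proof}

\subsection{Good seeds}

\begin{defn}
A seed $\s$ is \emph{good} if the following two conditions hold.
\begin{enumerate}
\item[(G1)] Every localized cluster monomial $x^a$ of $\s$ is a scalar multiple of $F_V$ for an exact $V\in\B$. We denote this web by $x^a$ too.
\item[(G2)] The matrix $M=(\J(x_i,x_j))_{i,j\in I}$ satisfies $Mb_k=-e_k$ and $M^Tb_k=e_k$ for all $k\in I_\uf$.
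\end{enumerate}
\end{defn}

In this subsection, $\s$ is a good seed. Exactness gives $\J(x^a,x^b)=a^TMb$.

The matrix $M$ is invertible. Indeed, let $c\in\Z^I$ satisfy $c^TM=0$. By (G2), the mutable entries of $c$ vanish, so $x^c\in\B$. The point $l^+_{x^c}$ has zero coordinates, so $c=0$ by Proposition \ref{prop:J}(3).

For $V\in\B$, define $g(V),h(V)\in\mathbb Q^I$ by
\[
Mg(V)=\big(\J(x_j,V)\big)_j,\qquad M^Th(V)=\big(\J(V,x_j)\big)_j .
\]
These are the coordinates of $l_V^-$ and $l_V^+$ in $\s$. Hence $g$ and $h$ are injective, $g(x^a)=h(x^a)=a$, and
\begin{equation}\label{eq:eval}
\begin{aligned}
(x^b)^t(l_V^+)&=h(V)^TMb, &\qquad \hat y_k^t(l_V^+)&=-h(V)_k,\\
(x^b)^t(l_V^-)&=b^TMg(V), & \hat y_k^t(l_V^-)&=g(V)_k .
\end{aligned}
\end{equation}

Write $a\preceq a'$ if $a-a'\in B\,\N^{I_\uf}$. By (G2), the matrix $B$ is injective, so this is a partial order. Proposition \ref{prop:J}(2), applied with $U=x_j$ for all $j$, gives
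\begin{equation}\label{eq:order}
g(V)\preceq g(V_1)+g(V_2),\qquad h(V)\succeq h(V_1)+h(V_2)\qquad\text{for }V\in\supp(F_{V_1}F_{V_2}).
\end{equation}

\begin{lemma}\label{lem:upper}
Let $U,V\in\B$. Then $F_V^t(l_U^+)\le\J(U,V)$, and every exponent $b$ of $F_V$ in $\s$ satisfies $h(V)\preceq b\preceq g(V)$. In particular, $g(V)$ and $h(V)$ lie in $\Z^I$.
\end{lemma}

\begin{proof}
For large $a$, the product $x^aF_V$ is a combination of cluster monomials. By (G1), this is its expansion in webs, so $x^{a+b}\in\supp(x^aF_V)$. Now \eqref{eq:order} gives the bounds on $b$. Proposition \ref{prop:J}(2) gives $\J(U,x^{a+b})\le\J(U,x^a)+\J(U,V)$. By exactness, this says that $(x^b)^t(l^+_U)\le\J(U,V)$.
\end{proof}

The webs $\rho^{\pm1}x_j$ are exact by Lemma \ref{lem:rho}. Proposition \ref{prop:J}(1) gives
\begin{equation}\label{eq:twist}
Mg(\rho^{-1}x_j)=M^Te_j,\qquad M^Th(\rho x_j)=Me_j .
\end{equation}
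Multiply these on the left by $b_k^T$ and use (G2). For $j\in I_\uf$, we find that the mutable parts of $g(\rho^{-1}x_j)$ and $h(\rho x_j)$ are both $-e_j$.

So for each $\gamma\in\Z^I$ there is a unique product
\[
P_\gamma=x^a\prod_{j\in I_\uf}F_{\rho^{-1}x_j}^{[-\gamma_j]_+}
\]
whose factors have $g$-vectors adding up to $\gamma$. The mutable part of $a$ is $[\gamma]_+$. Define $P'_\gamma$ in the same way, using $\rho x_j$ and $h$.

\begin{lemma}\label{lem:pointed}
For every $V\in\B$, both $x^{g(V)}$ and $x^{h(V)}$ occur in $F_V$. Moreover, $V$ lies in the supports of $P_{g(V)}$ and $P'_{h(V)}$.
\end{lemma}

\begin{proof}
Suppose first that $V$ is exact. Let $U=x^d$ be the product of the mutable variables. Then
\[
F_V^t(l^+_U)=\J(U,V)=d^TMg(V).
\]
By \eqref{eq:eval}, the monomial $x^{g(V)+Bn}$ has value $d^TMg(V)-\sum_kn_k$ at $l_U^+$. So Lemma \ref{lem:upper} forces $x^{g(V)}$ to occur in $F_V$.

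Now let $V$ be arbitrary and put $\gamma=g(V)$. The factors of $P_\gamma$ are exact, so $x^\gamma$ occurs in $P_\gamma$. It therefore occurs in $F_{V'}$ for some $V'\in\supp P_\gamma$. Lemma \ref{lem:upper} gives $\gamma\preceq g(V')$, and \eqref{eq:order} gives $g(V')\preceq\gamma$. As $g$ is injective, $V'=V$.

The proof for $h$ is the same, with $l_U^-$ in place of $l_U^+$.
\end{proof}

\subsection{Ideal triangulations}

Replacing $B$ by $-B$ in all seeds does not change the cluster variables. The next proposition fixes this sign for the rest of the paper.

\begin{proposition}\label{prop:base}
For one choice of the sign of $B$, the seed $\s_\T$ is good.
\end{proposition}

\begin{proof}
\emph{Condition (G1).} Let $Y$ be an inward tripod. The honeycomb $Y_n$ is the only reduced $\X$-web on its triangle with the weight of $F_Y^n$. So $F_Y^n$ is a multiple of $F_{Y_n}$, and likewise for $\bar Y$. Proposition \ref{prop:J}(2) gives
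\begin{equation}\label{eq:honey}
\J(U,Y_n)\le n\J(U,Y),\qquad \J(U,\bar Y_n)\le n\J(U,\bar Y).
\end{equation}
By \eqref{eq:face}, the support of $F_{Y_n}F_{\bar Y_n}$ contains $n$ parallel copies of $C$, and also $n$ parallel copies of $\bar C$. These are unions of edges, so they are exact by Corollary \ref{cor:sub}. Using Lemma \ref{lem:shear}(1), we get
\[
\J(U,Y_n)+\J(U,\bar Y_n)\ge n\max\{F_C^t(l^+_U),F_{\bar C}^t(l^+_U)\}=n\J(U,Y)+n\J(U,\bar Y).
\]
So equality holds in \eqref{eq:honey}, and $Y_n$ is exact. A cluster monomial of $\s_\T$ is a multiple of the function of a union of honeycombs and parallel copies of edges. This union is reduced, and it is exact by Corollary \ref{cor:sub}.

\emph{Condition (G2).} We have $(Mb_k)_j=\hat y_k^t(l^+_{x_j})$, which we compute by Lemma \ref{lem:shear}(2).

If $x_j$ is a tripod, then $W_+(x_j)$ consists of a honeycomb of size one in its triangle and of light corner arcs. So only $k=j$ gives a nonzero value, and this value is $\pm1$.

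If $x_j$ is an edge, then $W_+(x_j)$ consists of light arcs around its initial point and heavy arcs around its terminal point. The heavy arcs fill exactly the corners on one side of its terminal end. If the edge is interior, again only $k=j$ contributes, with value $\pm1$. If it is a boundary edge, the heavy arcs fill all or none of the corners at that point, and every value is zero.

Hence $Mb_k=\sigma_ke_k$ with $\sigma_k=\pm1$. In $W_-(x_j)$, the honeycomb is reversed and the heavy arcs fill the corners on the other side. So $M^Tb_k=-\sigma_ke_k$. Computing $b_j^TMb_k$ in two ways gives $\sigma_kb_{kj}=\sigma_jb_{kj}$ for mutable $j,k$. The mutable part of the quiver is connected, so all $\sigma_k$ are equal. We choose the sign of $B$ that makes them $-1$.
\end{proof}

\subsection{Compatibility with mutations}

\begin{proposition}\label{prop:step}
If $\s$ is good, then so is $\s'=\mu_k\s$.
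\end{proposition}

\begin{proof}
Throughout, $M$, $g$, $h$ and $\preceq$ refer to $\s$. Let $z$ be a localized cluster monomial of $\s'$ in which $x'_k$ has exponent $p\ge0$. Then $z=x^\gamma(1+\hat y_k)^p$ for some $\gamma\in\Z^I$.

\smallskip
\emph{Step 1: $z$ is a multiple of a web.} Expand $z\in\mathscr U$ in webs. If $g(V)$ is maximal among $V\in\supp z$, then $x^{g(V)}$ occurs in $z$, by Lemmas \ref{lem:upper} and \ref{lem:pointed} and the injectivity of $g$. Hence $g(V)\preceq\gamma$ for all $V\in\supp z$. In the same way, $h(V)\succeq\gamma+pb_k$.

Fix $V\in\supp z$. By Lemma \ref{lem:upper}, we have $F_V=x^\gamma Q(\hat y_k)$ for a polynomial $Q$ of degree at most $p$. So
\[
F_V=z\cdot\frac{Q(\hat y_k)}{(1+\hat y_k)^p}.
\]
In $\s'$, both $z$ and $\hat y_k$ are Laurent monomials, and $F_V$ is a Laurent polynomial. The fraction is therefore constant, and $z$ is a multiple of $F_V$. By Lemma \ref{lem:pointed},
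\begin{equation}\label{eq:gh}
g(V)=\gamma,\qquad h(V)=\gamma+pb_k .
\end{equation}

\smallskip
\emph{Step 2: $V$ is exact.} Let $U\in\B$. By Lemma \ref{lem:pointed}, $U$ lies in the support of
\[
P'_{h(U)}=x^a\prod_jF_{\rho x_j}^{c_j},\qquad c_j=[-h(U)_j]_+,\qquad h(U)=a+\sum_jc_j\,h(\rho x_j).
\]
Since $x^a$ is exact, $\J(x^a,V)=a^TM\gamma$. By Proposition \ref{prop:J}(1), \eqref{eq:twist}, \eqref{eq:gh} and (G2),
\[
\J(\rho x_j,V)=\J(V,x_j)=h(V)^TMe_j=h(\rho x_j)^TMh(V)=h(\rho x_j)^TM\gamma+p\,\delta_{jk}.
\]
Now apply Proposition \ref{prop:J}(2) in the first argument, and then \eqref{eq:eval}:
\[
\J(U,V)\le\J(x^a,V)+\sum_jc_j\,\J(\rho x_j,V)=h(U)^TM\gamma+p\,[-h(U)_k]_+=z^t(l_U^+).
\]
The opposite inequality is Lemma \ref{lem:upper}. This proves (G1) for $\s'$.

\smallskip
\emph{Step 3: condition (G2).} We must show that the exchange ratios of $\s'$ satisfy
\[
(\hat y_j')^t(l^\pm_{x_i'})=\mp\delta_{ij}\qquad(i\in I,\ j\in I_\uf).
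\]
For $i\ne k$, this holds for the ratios $\hat y_j$, and \eqref{eq:tropX} changes nothing because $y_k=0$. For $i=k$, use \eqref{eq:eval} and \eqref{eq:gh} with $\gamma=u_k$ and $p=1$. The values of the $\hat y_j^t$ at $l^+_{x_k'}$ and $l^-_{x'_k}$ are the mutable entries of $e_k-[b_k]_+$ and $-e_k+[-b_k]_+$. The rule \eqref{eq:tropX} sends these to $-e_k$ and $e_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that there are at least two marked points. By Propositions \ref{prop:base} and \ref{prop:step}, every seed is good. So each cluster monomial $z$ is a multiple of $F_V$ for an exact $V\in\B$. It remains to determine the scalar and to exclude negative multiplicities.

\emph{The scalar.} Work in $\s_\T$. A cluster variable has leading coefficient $1$ by \cite[Theorem 1.7]{DWZ10}. The factors of $P_{g(V)}$ are cluster variables or invertible frozen variables, so its leading coefficient is $1$. By the proof of Lemma \ref{lem:pointed}, this coefficient is the product of the coefficient of $F_V$ in $P_{g(V)}$ and the leading coefficient of $F_V$. Both are integers, so $F_V$ has leading coefficient $\pm1$. Hence $z=\pm F_V$.

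\emph{The multiplicities.} The ring $\mathscr S$ consists of the invariants of a connected group without characters acting on a product of copies of $\SL_3$. So it is factorial \cite[Theorem 3.17]{PV94}.

We claim that the function $F_c=\xi_a(\tau f_b)$ of a boundary arc $c$, with holonomy $\tau$, is prime. Its factors are homogeneous and invariant under the center. So in any factorization, one factor depends only on the local system. At a zero of that factor, $F_c$ vanishes for all flags, which forces $a=b$ and $\tau$ central. If $a=b$, there is a second boundary component, so $\tau$ is a free generator and is central only in codimension $8$. The factor therefore has no zeros and is constant. This proves the claim.

The multiples of $F_c$ in $\mathscr S$ are spanned by the webs that contain $c$. So $F_c$ divides neither another variable of $\s_\T$ nor the function of a web that does not contain $c$. The Laurent expansion of $z$ in $\s_\T$ has no frozen variable in its denominator \cite[Proposition 11.2]{FZ03}. Clearing denominators in $z=\pm F_V$ shows that $c$ has non-negative multiplicity in $V$. Thus $[V]\in\WX$.

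Exactness of $V$ is the formula $\I(W,V)=z^t(l_W)$. So $i_\s([W])$ is the coordinate vector of $l_W$ in $\s$, and the remaining claims follow from Theorem \ref{thm:SSW}(3).

Finally, if $\hat S$ has one marked point, add a second one next to it. This attaches a triangle to $\T$, and every seed extends to the new surface. An old cluster monomial has weight zero at the new point, so its web is a web on $\hat S$. The old $\A$-webs keep their intersection numbers with such webs, and the theorem follows.
\end{proof}

\section{Fock--Goncharov Moduli Spaces}

In this section we apply Theorem \ref{thm:main} to Grassmannians, to the quantized moduli space and to punctured surfaces. We then prove Theorem \ref{thm:pairing}.

\subsection{Grassmannians}

The homogeneous coordinate ring of $\operatorname{Gr}(3,n)$ is the ring of $\SL_3$-invariants of $n$ vectors. We give it the cluster structure of Scott \cite{Sc06}.

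\begin{corollary}\label{cor:Gr}
Every cluster monomial of $\operatorname{Gr}(3,n)$ is, up to sign, the invariant of a non-elliptic web.
\end{corollary}

\begin{proof}
Let $\hat S$ be a disk with $n$ marked points. We use the following observation. Suppose that $x_kf=M_1+M_2$, where $x_k$ is mutable, $f\in\mathscr U$, and $M_1,M_2$ are coprime squarefree monomials in the other variables of the seed. Since $f$ is Laurent in the adjacent seed, the exchange binomial of $x_k$ divides the irreducible binomial $M_1+M_2$. So they are equal, and $f=x'_k$.

Put $\Delta_{ijk}=\det(f_i,f_j,f_k)$ and $q_{ij}=\xi_i(f_j)$. Start with the triangulation whose diagonals meet at the point $1$. For $3\le i\le n-1$, the linear relations among four vectors give
\begin{align*}
q_{i1}\,\Delta_{i-1,i,i+1}&=q_{i,i-1}\,\Delta_{1,i,i+1}+q_{i,i+1}\,\Delta_{1,i-1,i},\\
q_{1i}\,\Delta_{1,2,i+1}&=q_{12}\,\Delta_{1,i,i+1}+q_{1,i+1}\,\Delta_{1,2,i}.
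\end{align*}
Mutate at all these $q_{i1}$, and then at $q_{13},\dots,q_{1,n-1}$ in order. By the observation, the resulting seed contains all $\Delta_{1,2,i}$, $\Delta_{1,i,i+1}$ and $\Delta_{i-1,i,i+1}$. These form the standard rectangles cluster of $\operatorname{Gr}(3,n)$.

The exchange relations of that cluster involve squarefree monomials, so they are also exchange relations of our seed. Its mutable quiver is connected, so the corresponding columns of the two exchange matrices agree up to one common sign. Hence every cluster monomial of $\operatorname{Gr}(3,n)$ is a cluster monomial of $\A_{\SL_3,\hat S}$. By Theorem \ref{thm:main} it is $\pm F_V$. As it does not involve the $\xi_i$, all ends of $V$ carry vectors.
\end{proof}

\subsection{Quantum webs}

Let $\mathscr S^q$ be the skein algebra of \cite{IY23} over $\Z[q^{\pm1/2}]$. It has a bar-invariant basis $F^q_V$ indexed by $\WX$. By \cite[Theorem 2]{IY23}, its localization $\mathscr S^q[\partial^{-1}]$ at the boundary arcs lies in the quantum cluster algebra $\mathscr A^q$. The edges and the inward and outward tripods of triangulations are quantum cluster variables.

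\begin{theorem}\label{thm:quantum}
Let $\hat S$ have no punctures and at least two marked points. Every quantum cluster monomial equals $\pm F^q_V$ for some $[V]\in\WX$. In particular, $\mathscr S^q[\partial^{-1}]=\mathscr A^q$.
\end{theorem}

\begin{proof}
The quantum skein relations involve the same diagrams as the classical ones. So Propositions \ref{prop:mono} and \ref{prop:J}(2) hold for the supports of quantum products.

We show by induction on seeds that each quantum cluster monomial is a scalar multiple of $F_V^q$, where $V$ is the web of its classical limit. For $\s_\T$, this follows from weights as in Proposition \ref{prop:base}. If it holds for $\s$, then the proof of Lemma \ref{lem:upper} shows that the exponents of every $F_V^q$ in $\s$ lie between $h(V)$ and $g(V)$.

Let $z$ be a quantum cluster monomial of $\mu_k\s$, with classical web $V$. Then $z=x^\gamma R(\hat y_k)$, where $R$ has degree $p$ and $R(0)\ne0$. By \eqref{eq:gh}, we have $F_V^q=x^\gamma Q(\hat y_k)$ with $\deg Q\le p$. Since $F^q_V$ is Laurent in $\mu_k\s$, the ratio $Q/R$ is constant. This completes the induction.

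The leading coefficient of a quantum cluster variable is a power of $q^{1/2}$ \cite{Tr11}. The argument for the scalar in the proof of Theorem \ref{thm:main} then shows that each multiple is a unit of $\Z[q^{\pm1/2}]$. By bar-invariance, it is $\pm1$.
\end{proof}

\subsection{Punctured surfaces}

Now let $\hat S$ be any decorated surface. The Weyl group at a puncture acts by cluster transformations \cite{GS18}. It produces cluster variables whose weight at the puncture is not dominant, and these cannot be webs.

Let $\mathcal C$ be a set of edges of a triangulation $\T$ such that every puncture is an endpoint of one of them. Cutting along $\mathcal C$ gives surfaces without punctures. Choose a seed on each of them, and identify the two copies of each frozen variable on $\mathcal C$. We call the resulting positive coordinate system on $\A_{\SL_3,\hat S}$ a \emph{glued chart}. Taking all edges of $\T$ gives the chart of $\T$.

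\begin{proposition}\label{prop:punct}
Every coordinate $x$ of a glued chart is $\pm F_V$ for a reduced $\X$-web $V$, and $\I(W,V)=x^t(l_W)$ for all $[W]\in\WA$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the piece that carries $x$, and let $V\subset\Sigma$ be the web given by Theorem \ref{thm:main}. It stays reduced on $\hat S$, since a disk face with at most one marked corner cannot contain an edge of $\mathcal C$.

Put $W$ in the position of Theorem \ref{thm:SSW}, and pass to the cover of $\hat S$ with fundamental group $\pi_1(\Sigma)$. Any homotopy of $V$ lifts to a surface $\Sigma'$ without punctures, obtained from $\Sigma$ by attaching finitely many triangles. The lift of $W$ is non-elliptic on $\Sigma'$. Push the boundary inward as in Lemma \ref{lem:tighten} to obtain a reduced web $W'$. Only H-faces are crossed, because the edges already meet $W$ minimally.

Let $U$ be a reduced $\X$-web on $\Sigma'$. We claim that the minimum of $i(W,U')$ over the diagrams $U'$ homotopic to $U$ in $\Sigma'$ is $\I(W',U)$. Indeed, Proposition \ref{prop:mono} replaces $U'$ by an embedded representative. The same proposition, with the two roles exchanged as in Section \ref{sec:shift}, then replaces $W$ by $W'$. Conversely, $U$ can be drawn inside the shrunken surface.

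Taking for $U$ the edges and tripods shows that $l_{W'}$ has the same coordinates as $l_W$. Taking $U=V$, Theorem \ref{thm:main} shows that the minimum is $x^t(l_W)$ for every $\Sigma'$. For $\Sigma'=\Sigma$, it is attained by a web embedded in $\hat S$.
\end{proof}

\subsection{Intersection pairings}

We return to surfaces without punctures. We use two properties of theta functions from \cite{GHKK18}: they include the localized cluster monomials, and in every seed $\vartheta_m$ is $x^m$ times a polynomial in the $\hat y_k$ with constant term $1$. Polynomiality holds here by \cite{GS18}.

\begin{proof}[Proof of Theorem \ref{thm:pairing}]
Every seed $\s$ is good. By Lemmas \ref{lem:upper} and \ref{lem:pointed}, $F_V$ has the leading monomial $x^g$, where $g=g(V)$. Let $\tilde g$ be the image of $g$ under \eqref{eq:tropX}. In $\s'=\mu_k\s$ we have
\[
(x')^{\tilde g}=x^g\,\hat y_k^{[g_k]_+}(1+\hat y_k)^{-g_k}.
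\]
We evaluate this at $l^+_{x_j'}$, using \eqref{eq:eval} and \eqref{eq:gh}. For $j\ne k$ the value is $(Mg)_j=\J(x_j',V)$. For $j=k$ it is
\[
(u_k+b_k)^TMg+[g_k]_+-g_k=u_k^TMg+[g_k]_+=(x_k')^t(l_V^-)=\J(x_k',V).
\]
These are the equations that define $g(V)$ in $\s'$. So the leading exponents are the coordinates of one tropical point $m_V$.

Since $\langle l_W,m_V\rangle_\s=(x^g)^t(l_W)$, the first inequality of \eqref{eq:sandwich} follows from Lemma \ref{lem:pointed}. The second is Lemma \ref{lem:upper}.

Suppose that the mutable entries of $g(V)$ are non-negative in $\s$. Then $V=x^{g(V)}$, because $g$ is injective. So $V$ is exact, $F_V$ is a multiple of $\vartheta_{m_V}$, and all four numbers agree.

Suppose instead that $\hat y_k^t(l_W)\le0$ for all $k$ in $\s$, and write $W=W_+(U)$. By \eqref{eq:eval} and the injectivity of $h$, we have $U=x^a$ with $a=h(U)$. So $\I(W,V)=a^TMg(V)=\langle l_W,m_V\rangle_\s$. The inequalities $\hat y_k^t(l_W)\le0$ show that this is also $\vartheta_{m_V}^t(l_W)$.
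\end{proof}

We end by showing that the maximum formula conjectured in \cite[\S4.3]{SSW} fails outside the cluster complex.

\begin{example}\label{ex:counter}
(1) Take the seed of rank two with $\hat y_1=x_2^{-3}$ and $\hat y_2=x_1^3$, and let $m=(-1,2)$. By \cite{CGM17}, the theta function is the greedy element
\[
\vartheta_m=\frac{1+x_1^3+x_2^3}{x_1x_2}=x^m(1+\hat y_1+\hat y_1\hat y_2).
\]
For $l=(2,1)$ we have $B^Tl=3m$. Both sides of this equation mutate by \eqref{eq:tropX}, so it holds in every seed. By skew-symmetry, $\langle l,m\rangle_\s=0$ for all $\s$. However, $\I_{FG}(l,m)=3$.

(2) Let $\hat S$ be a torus with one boundary component and two marked points. Let $V$ be a theta graph onto which $\hat S$ retracts, and let $W=W_-(V)=\bar V$. Since $V$ has weight zero, the frozen entries of $Mg(V)$ vanish in every seed. By (G2), $g(V)=Bc$ for some $c$. So
\[
\langle l_W,m_V\rangle_\s=g(V)^TMg(V)=-\sum_{j,k\in I_\uf}c_jb_{jk}c_k=0
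\]
for all $\s$. However, $\I(W,V)>0$, because $W$ and $V$ contain loops with nonzero algebraic intersection.
\end{example}

\end{document}
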